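\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\V}{\mathbf{V}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
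\newcommand{\h}{\mathfrak{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\jj}{\mathfrak{j}}
\title{Hodge classes of low codimension on powers of the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hodge and Tate conjectures in every codimension up to $2g-6$ for the moduli space of principally polarized abelian varieties of dimension $g\geq 9$ with prime power level, and for all fibre powers of its universal family. Similar bounds hold for $3\leq g\leq 8$. The Hodge classes in this range are built from $\lambda$-classes, divisors, and loci of abelian varieties containing an elliptic curve. The range is sharp for this description, since $\mathcal A_g$ itself has further Hodge classes in codimension $2g-5$.
\end{abstract}

\maketitle

\section{Introduction}

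Let $\A_g(N)$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure, and let $\X^n$ be the $n$th fibre power of its universal family. The cohomology of $\X^n$ is a sum of cohomology groups of symplectic local systems on $\A_g(N)$, and these are governed by automorphic forms. One can therefore locate Hodge classes on $\X^n$ without knowing any cycles that represent them, which makes these varieties a natural test of the Hodge and Tate conjectures.

For Shimura varieties of orthogonal type and for ball quotients, the conjectures are known in low codimension by work of Bergeron, Millson and M\oe glin, partly with Li \cite{bmm,blmm}. They use Arthur's classification to find the automorphic representations carrying Hodge classes, and then match these with special cycles. For $g=2$ see also \cite{hh}, and \cite{cheng} for nontrivial local systems.

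When $g\geq3$ there are no special divisors, and less is known. The first natural cycles beyond the $\lambda$-classes are the $d$-elliptic loci, which have codimension $g-1$. At level one, Ta\"ibi showed that the pure cohomology of $\A_g$ is spanned by $\lambda$-classes below degree $2g-2$ \cite[Theorem 33]{ht}; see also \cite{cpt}. Garc\'ia, Greer and Iribar L\'opez \cite{ggi} and Yao \cite{yao} proved that the classes of the $d$-elliptic loci are the coefficients of a modular form. It is conjectured in \cite{ggi} that these classes and the $\lambda$-classes span the pure part of $H^{2g-2}(\A_g)$. This is proved there for $g\leq 7$, for $g=12$, and for even $g$ between $16$ and $6000$.

Here we treat about twice as many codimensions, together with all fibre powers. Put $\kappa(g)=2g-6$, with the three exceptions
\[ \kappa(3)=2,\qquad \kappa(6)=5,\qquad \kappa(8)=9. \]
Our main result, Theorem \ref{main}, says that \emph{if $g\geq3$, $n\geq0$ and $N\geq 1$ is a power of a prime, then the Hodge and Tate conjectures hold for $\X^n$ in every codimension $k\leq\kappa(g)$}. The required cycles are all obtained from $\lambda$-classes, divisors and $d$-elliptic loci. Theorem \ref{sharp} shows that for $g=7$ and $g\geq9$ these cycles no longer suffice in codimension $\kappa(g)+1$, even on $\A_g$.

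The general plan is that of \cite{bmm,blmm}, but we do not use theta series. A new difficulty appears in codimension $g$. From there on, the $L^2$-cohomology contains classes of type $(k,k)$ which are not obtained from lower degree by multiplying with $\lambda$-classes, and no further special cycles are available to account for them. We show that this surplus dies in ordinary cohomology.

The article is organized as follows. Section 2 defines the $d$-elliptic cycles with coefficients. In Section 3 we list the automorphic representations that can carry Hodge classes in our range; the nontrivial ones are indexed by elliptic newforms. Section 4 shows that each of these is reached by the $d$-elliptic cycles, by restricting to the boundary and finding a modular symbol. Section 5 removes the surplus classes using Eisenstein series. The main theorem is deduced in Section 6, and Section 7 concerns codimension $2g-5$.

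\begin{convention}
Throughout, $g\geq3$, and cohomology has complex coefficients unless otherwise indicated. For $N\leq2$ the spaces are Deligne--Mumford stacks. A Hodge class on a smooth variety is a rational class of type $(k,k)$ in $W_{2k}H^{2k}$. A Tate class is a class in $H^{2k}_{\text{\'et}}(-,\Q_\ell(k))$ fixed by an open subgroup of the Galois group of a number field of definition. The conjectures assert that such classes lie in the span of algebraic cycles \cite{jannsen}.
\end{convention}

\begin{rem}
We rely on Arthur's classification for $\Sp_{2g}$ \cite{arthur}. For the auxiliary results assumed in that book, see \cite{agikms} and \cite{hd}.
\end{rem}

\section{The $d$-elliptic cycles}

\begin{notation}
Let $W=\Q^{2g}$, with symplectic basis $e_i,f_i$, and put $G=\Sp(W)$. Let $\h_g$ be Siegel space, so that $\A_g(N)=\Gamma(N)\backslash\h_g$. The representation $V_\mu$ of $G$ with highest weight $\mu$ defines a variation of Hodge structure $\V_\mu$ of weight $|\mu|$. We write $\V$ for the standard one, and $(m,m)$ for $(m,m,0,\dots,0)$. Put
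\[ \HH^i_\mu=\varinjlim_N H^i(\A_g(N),\V_\mu). \]
By strong approximation the action of $G(\Q)$ on $\HH^i_\mu$ extends to a smooth action of $G(\Af)$. The cohomology at level $N$ is the subspace fixed by the closure $K(N)$ of $\Gamma(N)$.
\end{notation}

Let $U\subset W$ be a nondegenerate plane, and let $\epsilon_U$ be the projection onto $U$ along $U^\perp$. The complex structures commuting with $\epsilon_U$ form a submanifold $\h_U\cong\h_1\times\h_{g-1}$ of $\h_g$. Its quotient $Z_U$ by the stabilizer of $U$ in $\Gamma(N)$ is a smooth variety, finite over $\A_g(N)$. The image is a component of the \emph{$d$-elliptic locus}, which parametrizes abelian varieties containing an elliptic curve of degree $d$. Here $d$ is the denominator of $\epsilon_U$.

Over $Z_U$ the universal family is isogenous to a product, so the restriction of $\V_\mu$ is described by branching to $\Sp(U)\times\Sp(U^\perp)$, as in \cite{p13} for $g=2$. We need only one invariant vector. Realize $V_{m,m}$ as the space of homogeneous polynomial functions of degree $m$ on the cone of bivectors $x\wedge y$ with $\langle x,y\rangle=0$. Then
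\[ t_U(x\wedge y)=\langle\epsilon_Ux,y\rangle^m \]
is fixed by $\Sp(U)\times\Sp(U^\perp)$. It gives a flat section of type $(m,m)$ over $Z_U$.

\begin{defn}
Let $Y$ be the affine variety of self-adjoint projections of rank two on $W$. For $\varphi\in C_c^\infty(Y(\Af))$, let $z(\varphi)\in\HH^{2g-2}_{m,m}$ be the class of the locally finite cycle
\[ \sum_U\varphi(\epsilon_U)\,\h_U\otimes t_U. \]
We denote the space of all these classes by $\ZZ_m$.
\end{defn}

The map $\varphi\mapsto z(\varphi)$ commutes with $G(\Q)$, hence with $G(\Af)$. So every $K(N)$-invariant element of $\ZZ_m$ comes from a $K(N)$-invariant $\varphi$, and is a finite linear combination of Gysin images of sections $t_U$ at level $N$.

\begin{defn}
A class on $\X^n$ is \emph{elementary} if it is a linear combination of classes $\alpha\beta$, where $\alpha$ is a monomial in the Chern classes $\lambda_i$ of the Hodge bundle and $\beta$ is either
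\begin{enumerate}
\item a product of divisor classes on $\X^n$, or
\item the pushforward of a product of divisor classes on some $\X^n\times_{\A_g(N)}Z_U$.
\end{enumerate}
Empty products are allowed.
\end{defn}

Fibrewise multiplication by integers splits the Leray spectral sequence, and gives a decomposition of mixed Hodge structures
\begin{equation}\label{leray}
H^{r}(\X^n)=\bigoplus_{i+j=r}H^i(\A_g(N),\wedge^j(\V^{\oplus n})).
\end{equation}
It is compatible with products and with pushforward along $Z_U\to\A_g(N)$.

\begin{lem}\label{elem}
A morphism of local systems $\V_{m,m}\to\wedge^j(\V^{\oplus n})$ sends $\ZZ_m^{K(N)}$ to elementary classes. A morphism $\C\to\wedge^j(\V^{\oplus n})$ sends $1$ to an elementary class.
\end{lem}

\begin{proof}
The image of $t_U$ is an invariant of $\Sp(U)\times\Sp(U^\perp)$ in the exterior algebra of $U^{\oplus n}\oplus(U^\perp)^{\oplus n}$. By the first fundamental theorem of invariant theory it is a polynomial in invariants of degree two. These are classes of divisors on $\X^n\times_{\A_g(N)}Z_U$, obtained from the polarizations and Poincar\'e bundles of the two isogeny factors. The second statement is proved in the same way, using $G$.
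\end{proof}

\section{The relevant automorphic representations}

Let $\g$ be the complex Lie algebra of $G$, let $K=\Un(g)$, and let $\p=\p^+\oplus\p^-$ be the complexified tangent space of $\h_g$. Harmonic forms give an equivariant map
\begin{equation}\label{l2}
\bigoplus_\Pi H^i(\g,K;\Pi_\infty\otimes V_\mu)\otimes\Pi_f\longrightarrow\HH^i_\mu,
\end{equation}
where $\Pi$ runs over the discrete automorphic spectrum of $G$, with multiplicity. The source is the $L^2$-cohomology \cite{bc}. The map respects Hodge types, and its image is the lowest weight part $W_{i+|\mu|}\HH^i_\mu$ \cite[Theorem 5.4]{hz}.

\begin{notation}
If $i+|\mu|=2k$, we write $B^i_\mu$ for the part of type $(k,k)$ in $W_{2k}\HH^i_\mu$. It is a semisimple $G(\Af)$-module.
\end{notation}

We recall from \cite{vz} which $\Pi_\infty$ occur in \eqref{l2}. A vector $x\in\R^g$, viewed in the Cartan subalgebra of $K$, defines a parabolic subalgebra $\q=\mathfrak l\oplus\mathfrak u$ of $\g$, with real Levi group $L$. Put
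\[ R^\pm=\dim(\mathfrak u\cap\p^\pm)=\#\{i\leq j:\pm(x_i+x_j)>0\}. \]
Every irreducible unitary representation having cohomology with coefficients in $V_\mu$ is of the form $A_\q(\mu')$. Here $\mu'$ is a Weyl conjugate of $\mu$ which is orthogonal to the roots of $\mathfrak l$ and nonnegative on those of $\mathfrak u$. The cochain complex of $A_\q(\mu')$ has zero differential, and is isomorphic to the cohomology of the compact dual of $L/(L\cap K)$, shifted by $R^++R^-$. The cochains have bidegrees $(R^++j,R^-+j)$ with $j\geq0$. They take values in the Hodge component $\V_\mu^{u,u'}$ with $u-u'=\sum\mu'_i$, so their Hodge types are
\begin{equation}\label{type}
(R^++j+u,\;R^-+j+u'),\qquad u,u'\geq0.
\end{equation}

\begin{notation}
Let $\sigma_m$ be the representation with $x=(1,0,\dots,0,-1)$ and $\mu'=mx$. Then $\mu=(m,m)$, $R^\pm=g-1$ and $L=\Un(1,1)\times\Sp_{2g-4}(\R)$. The cohomology of $\sigma_m$ has dimension $2^{g-1}$ and lies in even degrees. It begins with a line in degree $2g-2$.
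\end{notation}

\begin{lem}\label{arch}
If $A_\q(\mu')$ has cohomology of Hodge type $(k,k)$ with $k\leq\kappa(g)$, then it is trivial or equal to some $\sigma_m$.
\end{lem}

\begin{proof}
By \eqref{type} we have $R^\pm\leq\kappa(g)$. Let $x$ have $a$ positive and $b$ negative entries. By symmetry we may assume $a\geq b$. Clearly
\[ R^+\geq a(a+1)/2+a(g-a-b). \]
Put $c(g)=g(g+2)/8$ for even $g$, and $c(g)=(g-1)(g+5)/8$ for odd $g$. If $2\leq a\leq g/2$, then $R^+\geq a(2g+1-3a)/2$. This is concave in $a$, and its values at $a=2$ and $a=\lfloor g/2\rfloor$ are $2g-5$ and $c(g)$. If $a>g/2$, then $R^+\geq a(a+1)/2>c(g)$. Now $c(g)\geq2g-5$ apart from $c(6)=6$ and $c(8)=10$, and $c(3)=2$. So $a\geq2$ would give $R^+>\kappa(g)$ in every case.

We may thus take $x=(x_1,0,\dots,0,x_g)$ and, again by symmetry, $x_1\geq-x_g\geq0$. Then $\mu'=(m_1,0,\dots,0,-m_2)$. If $x_1>x_g=0$, the two entries of \eqref{type} differ by $g+m_1>0$. If $x_1>-x_g>0$, then $m_1\geq m_2$ and they differ by $1+m_1-m_2>0$. Only $x=0$ and $x_1=-x_g>0$ remain.
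\end{proof}

Next we state what is needed from \cite[Theorems 1.5.1 and 1.5.2, Proposition 7.4.1]{arthur}. The discrete spectrum is a direct sum over parameters $\psi=\boxplus\,\pi_i[d_i]$ of dimension $2g+1$ and trivial determinant. The $\pi_i$ are self-dual cuspidal representations, of symplectic type exactly when $d_i$ is even, and $\psi$ is determined by almost all Satake parameters. At each place $v$ there is a finite packet of representations, each carrying a character of the component group $S_{\psi_v}$. Unramified members have trivial character. The packet contains the $L$-packet attached to $\psi_v$, compatibly with characters. The $\psi$-part of the spectrum is the sum of those tensor products of members whose characters multiply to Arthur's character $\varepsilon_\psi$ of $S_\psi$.

At finite places the packets are multiplicity free, by work of M\oe glin; see \cite{atobe}. If $\psi$ contributes to \eqref{l2}, then $\psi_\infty=\bigoplus_j\delta_j[n_j]\oplus\chi[2g_0+1]$, with $\delta_j$ irreducible of dimension two and $\chi$ a character. Its packet then consists of the $A_\q(\mu')$ with $L=\prod_j\Un(a_j,b_j)\times\Sp_{2g_0}(\R)$ and $a_j+b_j=n_j$, each taken once \cite{amr}.

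Let $\pi$ be the cuspidal representation of a holomorphic newform with trivial character, let $r\geq1$ satisfy $3r\leq g$, and consider
\[ \psi=\pi[2r]\boxplus1[2g+1-4r]. \]
Each $\pi_v$ is tempered, so the $L$-packet attached to $\psi_v$ has a single member. It is a Langlands quotient induced from a product of general linear groups, and it has trivial character. Let $\Pi_r(\pi)$ be the tensor product of these members, and put $\Pi(\pi)=\Pi_1(\pi)$.

\begin{lem}\label{exist}
Suppose that $\psi_\infty$ has the infinitesimal character of some $V_\mu$. Then $\Pi_r(\pi)$ occurs exactly once in the discrete spectrum, and its real component has $L=\Un(r,r)\times\Sp_{2g-4r}(\R)$.
\end{lem}

\begin{proof}
The group $S_\psi$ has order two. The value of $\varepsilon_\psi$ on its generator is the root number of $\pi$ raised to the power $\min(2r,2g+1-4r)=2r$; see \cite[\S8.3]{cl}. So $\varepsilon_\psi$ is trivial, which gives the first claim. Conjugation by the similitude $e_i\mapsto e_i$, $f_i\mapsto-f_i$ fixes the Langlands data of the real component. It also interchanges the members of the real packet attached to $\Un(a,b)$ and $\Un(b,a)$. Hence $a=b=r$.
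\end{proof}

\begin{lem}\label{local}
Let $r=1$ and let $v$ be finite. Then $S_\psi\to S_{\psi_v}$ is onto, and $\Pi(\pi)_v$ is the only member of the packet with trivial character.
\end{lem}

\begin{proof}
If $\pi_v$ is a principal series, then $\psi_v=\chi[2]\oplus[2g-3]\oplus\chi^{-1}[2]$. The group $S_{\psi_v}$ is trivial and the packet consists of one irreducible induced representation \cite[\S2.4]{atobe}.

Otherwise $\psi_v$ has two irreducible orthogonal summands, and $S_\psi\cong S_{\psi_v}$. We use Atobe's form of M\oe glin's parametrization \cite[Theorems 1.2 and 1.3]{atobe}. A member of the packet is specified by an integer $0\leq l\leq b/2$ and a sign $\eta$ for each summand, where $b$ is $2$ or $2g-3$ respectively. The sign is irrelevant when $l=b/2$. For the summand $[2g-3]$, the nonvanishing condition $(\star)$ of that paper forces $l=g-2$, and the sign condition determines $\eta$. So a member is determined by the pair $(l,\eta)$ of the summand $\pi_v[2]$.

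Its character takes the value $(-1)^{1+l}$ on this summand. (The correction term in the character formula vanishes, since the admissible order on the two segments is also the order of their centres.) The character is thus trivial only for $l=1$, and then $\eta$ is irrelevant.
\end{proof}

\begin{prop}\label{class}
Let $\Pi$ be a discrete automorphic representation which is unramified outside one prime $p$, and suppose that $\Pi_\infty=\sigma_m$. Then $\Pi=\Pi(\pi)$, where $\pi$ comes from a newform of weight $2g+2m$, trivial character and $p$-power level.
\end{prop}

\begin{proof}
Let $\psi$ be the parameter of $\Pi$, and write $\sigma_m=A_{\q'}(\mu')$ as a member of its real packet. The representation determines $\mathfrak u\cap\p$ up to conjugacy, hence also $\mathfrak l\cap\p$. The Lie algebra of $\Un(1,1)\times\Sp_{2g-4}(\R)$ is a maximal Levi subalgebra, and is generated by $\mathfrak l\cap\p$ and the Cartan subalgebra. So it is also the Levi subalgebra of $\q'$.

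The restriction of $\psi$ to Arthur's $\SL_2$ is therefore $[2]\oplus[2]\oplus[2g-3]$. By the conditions on type and determinant, $\psi=\pi[2]\boxplus1[2g-3]$ with $\pi$ cuspidal on $\GL_2$ of trivial central character. The infinitesimal character gives the weight.

For finite $v\neq p$ the character of $\Pi_v$ is trivial. Hence $\Pi_v=\Pi(\pi)_v$ by Lemma \ref{local}, and in particular $\pi_v$ is unramified. By Lemma \ref{exist} and its proof, $\varepsilon_\psi$ and the character of $\sigma_m$ are trivial too. The multiplicity formula now forces the character of $\Pi_p$ to be trivial, and Lemma \ref{local} applies at $p$ as well.
\end{proof}

\section{Restriction to the boundary}

In this section and the next we fix $p$ and $m$, and put $w=2g+2m$. We also fix a newform $f$ of weight $w$, trivial character and $p$-power level, generating $\pi$. We shall detect $\Pi(\pi)$ among the $d$-elliptic cycles at the boundary. For $g=2$, the nonvanishing of the class of the product locus was studied in this way by Petersen \cite{p16}.

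Let $I=\langle e_1,e_2\rangle$, and let $W'$ be spanned by the $e_i,f_i$ with $i\geq3$. The stabilizer of $I$ is a parabolic subgroup $P=MJ$, with Levi factor $M=\GL_2\times\Sp(W')$ and unipotent radical $J$. Identify the Lie algebra of $G$ with $\Sym^2W$, where $xy$ acts by $z\mapsto\langle x,z\rangle y+\langle y,z\rangle x$. The Lie algebra of $J$ is then $\jj=\Sym^2I\oplus I\cdot W'$. We have
\[ \h_g=J(\R)\times S,\qquad S=\h_1\times\R_{>0}\times\h_{g-2}. \]
The first two coordinates of $S$ record the conformal class and the inverse covolume of the Hodge metric on $I$. The metrics with $e_1\perp e_2$ give the imaginary axis $\gamma\subset\h_1$.

Choose a basis $y_1,\dots,y_{2g-4}$ of $W'$. For $u=ae_1+be_2\in I$, put
\[ c(u)=u^2\wedge uy_1\wedge\dots\wedge uy_{2g-4}\in\wedge^{2g-3}\jj,\qquad \beta(u)=u\wedge(af_2-bf_1). \]
The bivector $\beta(u)$ is isotropic. The factors of $c(u)$ span a nilpotent Lie subalgebra of $\jj$ which annihilates $\beta(u)$. So evaluating a cochain on $c(u)$, and the resulting element of $V_{m,m}$ on $\beta(u)$, defines a map of complexes
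\begin{equation}\label{ev}
C^\ast(\jj,V_{m,m})\longrightarrow\Sym^{w-2}I^\vee[-(2g-3)].
\end{equation}
It is $M$-equivariant once the target is twisted by a power of the determinant.

Take a $V_{m,m}$-valued form or current on $\h_g$ which is invariant under $\Gamma(N)$. Write it in a left invariant frame on $J(\R)$, average its coefficients over $(\Gamma(N)\cap J)\backslash J(\R)$, and apply \eqref{ev}. The result is a form or current on $S$, and both steps commute with the differential. This gives a map
\[ \rho\colon\HH^{2g-2}_{m,m}\longrightarrow\varinjlim_{\Gamma'}H^1(\Gamma'\backslash\h_1,\Sym^{w-2}I^\vee), \]
where $\Gamma'$ runs over congruence subgroups of $\SL_2(\Z)$. It is equivariant for $\GL_2(\Q)^+$ and invariant under the rational points of $\Sp(W')J$.

\begin{notation}
Let $U_0=\langle e_1,f_1\rangle$ and $N\geq3$. Let $z_N=z(\varphi)$, where $\varphi$ is the characteristic function of the integral projections congruent to $\epsilon_{U_0}$ modulo $N$. Let $K_\Delta\subset\GL_2(\widehat\Z)$ consist of the matrices which are diagonal modulo $N$, and put $\Delta=K_\Delta\cap\SL_2(\Z)$. Note that $K_\Delta$ fixes $z_N$.
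\end{notation}

\begin{lem}\label{symbol}
The class $\rho(z_N)$ is Poincar\'e dual to a nonzero multiple of the modular symbol
\[ \sum_{\delta\in\Delta/\pm1}\delta\big(\gamma\otimes a^{2g-3+m}b^{m+1}\big). \]
\end{lem}

\begin{proof}
It suffices to compute on $\Omega=J(\R)\times C\times(T,\infty)\times D$. Here $C\subset\h_1$ is the complement of small closed horoballs at the cusps, $D\subset\h_{g-2}$ is a small ball, and $T$ is large. On $\Omega$ the Hodge norms of lattice vectors outside $I$ are bounded below independently of $T\geq1$, as one sees from their images in $W/I^\perp$ and $I^\perp/I$. On the other hand $I\cap\Z^{2g}$ has a basis whose norms tend uniformly to zero as $T$ grows. At a point of $\h_U$ the projection $\epsilon_U$ is orthogonal for the Hodge metric, so it does not increase norms. Hence for large $T$, every $U$ in the cycle $z_N$ with $\h_U\cap\Omega\neq\emptyset$ satisfies $\epsilon_U(I)\subset I$.

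Such a projection splits $I\cap\Z^{2g}$ into two lines, congruent modulo $N$ to the coordinate axes. After applying a unique element of $\Delta/\pm1$ we have $e_1\in U$ and $e_2\in U^\perp$. Then $\epsilon_Uf_1\equiv f_1+y$ modulo $\Z e_1$, where $y$ is $N$ times an integral vector of $\langle e_2\rangle\oplus W'$. Thus $U=\exp(e_1y)U_0$. So the planes with $e_1\in U$ and $e_2\in U^\perp$ that occur form exactly the orbit of $U_0$ under $\Gamma(N)\cap J$.

Now $\h_{U_0}=J_0(\R)\times\gamma\times\R_{>0}\times\h_{g-2}$, where $J_0$ has Lie algebra $\jj_0=\langle e_1^2,e_2^2\rangle\oplus e_2\cdot W'$. The average of the current of the above orbit is therefore $\nu\otimes t_{U_0}$ times the current of integration along $\gamma\times\R_{>0}\times\h_{g-2}$, where $\nu$ is a nonzero volume form on $\jj/\jj_0$. This quotient has basis $e_1e_2,e_1y_1,\dots,e_1y_{2g-4}$, so $\nu(c(u))$ is a nonzero multiple of $a^{2g-3}b$. Finally $t_{U_0}(\beta(u))=(-ab)^m$.
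\end{proof}

\begin{prop}\label{bottom}
Suppose that $g-1+m\leq\kappa(g)$. Then the image of the $\Pi(\pi)$-summand of \eqref{l2} in $\HH^{2g-2}_{m,m}$ is nonzero and contained in $\ZZ_m$.
\end{prop}

\begin{proof}
For $\xi\in\HH^{2g-2}_{m,m}$, the function $h\mapsto\rho(h\xi)$ on $\GL_2(\Af)$ is a cohomology class on the adelic tower of modular curves. Pair it with the Eichler--Shimura classes of the holomorphic forms in $\pi$. Since $\pi$ is self-dual, this yields a $P(\Af)$-equivariant map
\[ \Lambda\colon\HH^{2g-2}_{m,m}\longrightarrow\pi_f\otimes|\det|^t \]
for some real $t$. Here $\Sp(W')J$ acts trivially on the target; equivariance for this group follows from the density of its rational points.

Choose a power $N\geq3$ of $p$ such that the level of $f$ divides $N^2$. The form $f(\tau/N)$ gives a vector of $\pi$ fixed by $K_\Delta$, and the modular curve of level $K_\Delta$ is the connected curve $\Delta\backslash\h_1$. By Lemma \ref{symbol}, the pairing of this vector with $z_N$ is a nonzero multiple of
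\[ \int_0^{i\infty}f(\tau/N)\,\tau^{j}\,d\tau, \]
where $j$ is $2g-3+m$ or $m+1$ according to the choice of coordinate on $\h_1$. This is a nonzero multiple of $L(f,j+1)$. The value $L(f,2g-2+m)$ is given by an absolutely convergent Euler product, since $g\geq3$, and the functional equation relates it to $L(f,m+2)$. Hence $\Lambda(z_N)\neq0$.

The class $z_N$ lies in $B^{2g-2}_{m,m}$ and is fixed by $K(N)$. By Lemma \ref{arch} and Proposition \ref{class}, it generates a direct sum of irreducible modules, each of which is trivial or of the form $\Pi(\pi')_f$. The map $\Lambda$ is nonzero on one of them. This one is not trivial, because $\pi_f$ contains no invariant line. By Frobenius reciprocity, $\Pi(\pi')_v$ embeds in a representation induced from a real twist of $\pi_v\otimes1$.

Let $\alpha^{\pm1}$ and $\alpha'^{\pm1}$ be the Satake parameters of $\pi$ and $\pi'$ at a prime $v\neq p$. We obtain an equality of multisets
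\[ \{\alpha'^{\pm1}v^{\pm1/2}\}=\{\alpha^{\pm1}v^{\pm t'}\} \]
with $t'$ real. As $|\alpha|=|\alpha'|=1$, it follows that $\alpha'=\alpha^{\pm1}$. So $\pi'=\pi$ by strong multiplicity one, and $\ZZ_m$ contains a copy of $\Pi(\pi)_f$. By Lemmas \ref{arch} and \ref{exist}, the only copy of $\Pi(\pi)_f$ in $B^{2g-2}_{m,m}$ is the image in question.
\end{proof}

\section{Residues of Eisenstein series}

Assume in this section that $g\geq4$. Let $\RR_g=(\wedge^\ast\p^\vee)^K$ be the algebra of invariant forms on $\h_g$. It has dimension $2^g$ and is generated by the Chern forms of the Hodge bundle. The cohomology of $\sigma_m$ is two-dimensional in degree $2g$, so it is not generated over $\RR_g$ by its lowest class. We shall find a second generator which is exact on $\A_g(N)$.

Let $\I(s)$ be the $(\g,K)$-module obtained by normalized induction from $\pi_\infty|\det|^s\otimes1$ on $P(\R)$. Its restriction to $K$ is independent of $s$, so its cochains
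\[ C^\ast=\mathrm{Hom}_K(\wedge^\ast\p\otimes V_{m,m}^\vee,\I(s)) \]
form a fixed $\RR_g$-module with a varying differential $d_s$.

\begin{lem}\label{cochains}
The even part of $C^\ast$ has dimension $2^{g-1}$. It is generated over $\RR_g$ by the line $C^{2g-2}$ and an element $\omega\in C^{2g}$. Moreover, there is $\eta\in C^{2g-1}$ with
\[ d_s\eta=d_{1/2}\eta+(s-\tfrac12)\omega. \]
\end{lem}

\begin{proof}
We have $K\cap M=\mathrm O(2)\times\Un(g-2)$. The restriction of $\pi_\infty$ to $\mathrm O(2)$ is induced from the sum $D^+$ of the characters of $\SO(2)$ of weights $w,w+2,\dots$. By Frobenius reciprocity,
\[ C^\ast=\mathrm{Hom}_{\SO(2)\times\Un(g-2)}(\wedge^\ast\p\otimes V_{m,m}^\vee,D^+). \]
Recall that $\p$ is the sum of $\Sym^2\C^g$ and its dual. The positive weights of $\SO(2)$ on $\p$ are thus $2$, with multiplicity two, and $1$, with multiplicity $2g-4$. Their sum is $2g$. The largest weight on $V_{m,m}^\vee$ is $2m$, with multiplicity one. So the largest weight on $\wedge^\ast\p\otimes V_{m,m}^\vee$ is exactly $w$. Its weight space is $\wedge^\ast\p_0$ tensored with a line of degree $2g-2$ fixed by $\Un(g-2)$, where $\p_0$ is the weight zero part of $\p$.

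The space $\p_0$ is the sum of the complexified tangent space of $\h_{g-2}$ and a plane on which $\Un(g-2)$ acts trivially. Let $E$ be the dual of this plane. Then
\[ C^{\ast+2g-2}\cong\wedge^\ast E\otimes\RR_{g-2}, \]
and $\RR_g$ acts through restriction of forms to $\p_0$. Let $\omega$ span $\wedge^2E$. The even part is $\RR_{g-2}\oplus\omega\RR_{g-2}$. Since $\RR_g\to\RR_{g-2}$ is onto and $\omega^2=0$, it is generated by $1$ and $\omega$.

Finally, view cochains as $P(\R)$-equivariant forms on $\h_g$. Passing from $1/2$ to $s$ multiplies such a form by $y^{s-1/2}$, where $y$ is the function on $\h_g$ defined by the character $|\det|$ of $P(\R)$. Hence $d_s=d_{1/2}+(s-\frac12)\,d\log y\wedge{}$. At the base point, $d\log y$ is nonzero and fixed by $K\cap M$, so it lies in $E$. Choose $\eta\in E$ with $d\log y\wedge\eta=\omega$.
\end{proof}

Consider the global representation induced from $\pi|\det|^s\otimes1$. Fix a holomorphic section at the finite places which is spherical outside $p$, and whose image under the standard intertwining operator $M_p(s)$ does not vanish at $s=1/2$. Such a section exists because standard intertwining operators have no zeros, as one sees from sections supported in the open Bruhat cell. Together with a vector $\phi\in\I(s)$ whose restriction to $K$ is independent of $s$, it defines an Eisenstein series $\mathrm{Eis}(s,\phi)$.

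\begin{lem}\label{residue}
The largest order $h$ of a pole of $\mathrm{Eis}(s,\phi)$ at $s=1/2$ is positive. The coefficient of $(s-\frac12)^{-h}$ is $q(\phi)\otimes\xi\in\Pi(\pi)$, where $q\colon\I(1/2)\to\sigma_m$ is a surjection and $\xi\in\Pi(\pi)_f$ is nonzero.
\end{lem}

\begin{proof}
The orders are bounded because $\I(1/2)$ is finitely generated. The part of the constant term along $P$ which is cuspidal on $\GL_2$ is the sum of the section and its image under the long intertwining operator. The places other than $p$ and $\infty$ contribute to this operator the factor
\[ \frac{L^p(s+2-g,\pi)\,\zeta^p(2s)}{L^p(s+g-1,\pi)\,\zeta^p(2s+1)}, \]
in the unitary normalization and with the Euler factors at $p$ removed. At $s=1/2$ the first term of the numerator is $L^p(f,m+2)$. We have seen that $L(f,m+2)\neq0$. The nonzero reciprocal roots of the Euler polynomial at $p$ have absolute value at least $p^{g+m-1}>p^{m+2}$, so $L^p(f,m+2)\neq0$ too. The factor therefore has a pole. As $M_\infty(s)$ has no zero either, $h\geq1$.

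The cuspidal exponents of $\mathrm{Eis}(s,\phi)$ are obtained by inserting a block $(s,s)$ or $(-s,-s)$ into the sequence $(2-g,\dots,-1)$. The exponent beginning with $(s,s)$ belongs to the section itself, which is holomorphic. For each of the others, all partial sums are negative at $s=1/2$, since $g\geq4$. By Langlands' criterion \cite[I.4.11]{mw}, the leading coefficient is square integrable.

We thus have a nonzero $(\g,K)$-map from $\I(1/2)$ to the discrete spectrum. Its image is spherical outside $p$, with the Satake parameters of $\pi[2]\boxplus1[2g-3]$. Besides $\sigma_m$, the real packet contains a representation with the $K$-type $(g+m+1,g+m+1,2,\dots,2)$, and its dual. These $K$-types have no vector fixed by $\Un(g-2)$, so they do not occur in $\I(1/2)$. The image is therefore a sum of copies of $\sigma_m$, and lies in $\Pi(\pi)$ by Proposition \ref{class}. There is only one copy, because $C^{2g-2}$ is a line.
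\end{proof}

\begin{prop}\label{surplus}
The image of the $\Pi(\pi)$-summand of \eqref{l2} in $\HH^\ast_{m,m}$ is generated, as a module over the $\lambda$-classes, by its part of degree $2g-2$.
\end{prop}

\begin{proof}
The map $q$ is surjective on cochains. The cochains of $\sigma_m$ are even and form a space of dimension $2^{g-1}$, so $q$ is bijective on the even part of $C^\ast$. Since their differential vanishes, $d_{1/2}\eta=0$. Lemma \ref{cochains} now gives an identity of meromorphic families of differential forms,
\[ d\,\mathrm{Eis}(s,\eta)=(s-\tfrac12)\,\mathrm{Eis}(s,\omega). \]
Comparing coefficients of $(s-\frac12)^{1-h}$ shows that the harmonic form $q(\omega)\otimes\xi$ is exact. As $\Pi(\pi)_f$ is irreducible, \eqref{l2} kills all of $q(\omega)\otimes\Pi(\pi)_f$. It then kills the products of these classes with $\RR_g$, and Lemma \ref{cochains} finishes the proof.
\end{proof}

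\begin{rem}
The same mechanism makes the area form of a modular curve the differential of the nonholomorphic Eisenstein series of weight two. For the vanishing of residual classes in their top degree, see \cite{rs}.
\end{rem}

\section{Hodge classes on fibre powers}

\begin{thm}\label{coeff}
Let $N$ be a power of a prime, and let $i+|\mu|=2k$ with $k\leq\kappa(g)$. The part of type $(k,k)$ in $W_{2k}H^i(\A_g(N),\V_\mu)$ vanishes unless $\mu=(m,m)$ for some $m\geq0$. In that case it is spanned by products of monomials in the $\lambda_j$ with classes in $\ZZ_m^{K(N)}$, together with monomials in the $\lambda_j$ if $m=0$.
\end{thm}

\begin{proof}
Consider a representation $\Pi$ with $K(N)$-fixed vectors which contributes to this Hodge type in \eqref{l2}. By Lemma \ref{arch}, $\Pi_\infty$ is trivial or equal to $\sigma_m$. In the first case $\Pi$ is trivial by strong approximation, and it contributes the image of $\RR_g$.

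In the second case $\Pi=\Pi(\pi)$ by Proposition \ref{class}, and $g-1+m\leq k\leq\kappa(g)$. If $i=2g-2$, Proposition \ref{bottom} applies. If $i>2g-2$, then $\kappa(g)\geq g$, so $g\geq7$, and we combine Propositions \ref{bottom} and \ref{surplus}. The $\lambda$-classes are fixed by $G(\Af)$, so we may take $K(N)$-invariants.
\end{proof}

\begin{thm}\label{main}
Let $g\geq3$ and $n\geq0$, and let $N\geq1$ be a power of a prime. For $k\leq\kappa(g)$, the part of type $(k,k)$ in $W_{2k}H^{2k}(\X^n)$ is spanned by elementary classes. The Hodge and Tate conjectures hold for $\X^n$ in codimension $k$.
\end{thm}

\begin{proof}
Each $\wedge^j(\V^{\oplus n})$ is a sum of variations $\V_\mu(-t)$ with $t\geq0$. So the first claim follows from \eqref{leray}, Theorem \ref{coeff} applied with $k-t$, and Lemma \ref{elem}. The elementary classes are spanned by rational algebraic classes, which proves the Hodge conjecture.

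A Tate class lies in $W_{2k}$ for reasons of weight. The quotient of $W_{2k}H^{2k}(\X^n)$ by the algebraic classes is the quotient of the cohomology of a smooth compactification by Gysin images and cycle classes. We have just shown that it has no part of type $(k,k)$. By Faltings' comparison theorem, its $\ell$-adic realization twisted by $\Q_\ell(k)$ is Hodge--Tate with no weight equal to zero. So it has no nonzero vector fixed by an open subgroup of the Galois group.
\end{proof}

\begin{rem}
On a smooth projective compactification of $\X^n$, the theorem says that a Hodge class of codimension $k\leq\kappa(g)$ is algebraic modulo classes supported on the boundary. For $k=2$ the Hodge classes supported on the boundary are algebraic by the Lefschetz $(1,1)$-theorem. In particular, the usual Hodge conjecture holds in codimension two for smooth projective compactifications of the sixfolds $\A_3(p^r)$.
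\end{rem}

\begin{rem}
The hypothesis on $N$ enters through Proposition \ref{class}. With two ramified primes the multiplicity formula allows nontrivial characters at both, and we make no claim about the resulting classes.
\end{rem}

\section{The case $N=1$; codimension $2g-5$}

We finish by showing that the description in Theorem \ref{main} does not extend to the next codimension. We need one more known fact. For a discrete representation $\Pi$, the restriction of \eqref{l2} to the $\Pi$-summand is nonzero in the lowest degree in which $\Pi_\infty$ has cohomology. This is due to Borel \cite{borel} when $\Pi$ is cuspidal, and to Rohlfs and Speh \cite{rs} when it is residual.

\begin{thm}\label{sharp}
Let $g=7$ or $g\geq9$. Then $H^{4g-10}(\A_g,\Q)$ contains a space of Hodge classes of dimension $\dim S_{2g-2}(\SL_2(\Z))>0$ in which no nonzero class is elementary.
\end{thm}

\begin{proof}
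Let $f$ be a normalized cuspidal eigenform of level one and weight $2g-2$, generating $\pi$. The parameter $\pi[4]\boxplus1[2g-7]$ has the infinitesimal character of the trivial representation. By Lemma \ref{exist}, the everywhere unramified representation $\Pi_2(\pi)$ occurs once in the discrete spectrum. Its real component has $x=(1,1,0,\dots,0,-1,-1)$, so $R^\pm=2g-5$. The other members of the real packet have cohomology only from degree $4g-9$ on.

The Hecke eigenspace of this parameter in the $L^2$-cohomology of $\A_g$ in degree $4g-10$ is therefore a line of type $(2g-5,2g-5)$. It injects into ordinary cohomology, by the fact just quoted and the irreducibility of $\Pi_2(\pi)_f$. Its Hecke eigenvalues are polynomials with rational coefficients in the Fourier coefficients of $f$. So $\mathrm{Aut}(\C)$ permutes these eigenspaces of $W_{4g-10}H^{4g-10}(\A_g)$ as $f$ varies. Their sum is thus defined over $\Q$, and is spanned by Hodge classes.

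Multiplication by $\lambda$-classes commutes with Hecke operators, and the divisor classes on $\A_g$ and on the $Z_U$ are multiples of $\lambda_1$. By Lemma \ref{arch} and Proposition \ref{class}, the elementary classes therefore lie in the sum of the eigenspaces of the parameters $1[2g+1]$ and $\pi'[2]\boxplus1[2g-3]$. These differ from $\pi[4]\boxplus1[2g-7]$.
\end{proof}

\begin{rem}
The first example is a class in $H^{18}(\A_7)$, attached to the discriminant form. We do not know whether the classes of Theorem \ref{sharp} are algebraic. By Theorem \ref{main}, for these $g$ the Hodge conjecture for $\A_g$ cannot fail in any smaller codimension.
\end{rem}

\end{document}
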